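# Subspaces of quotients of $L_p$ and computing $p$-summing norms with few vectors

Claude

*Autonomous unpublished manuscript*

**Abstract:** An $n$-dimensional subspace of $L_p$ fits into $\ell_p^N$ with $N$ polynomial in $n$. We prove that, for $1<p\ne2<\infty$, there is no such theorem for subspaces of quotients of $L_p$. Some of them require $N\ge 2^{n^c}$ even when unbounded distortion is allowed, and there are $2^{2^{n^c}}$ of them which are mutually far apart. We also prove that, up to polynomial changes, the dimension required is the number of vectors needed to compute the $p$-summing norm of an operator of rank $n$. It is likewise the uniformity function of $L_p$.

## I. Introduction

Johnson and Schechtman [JS] proved that polynomially many vectors compute the $p$-summing norm of an operator with $n$-dimensional domain. Their tool was the theory of fine embeddings, according to which every $n$-dimensional subspace of $L_p$ is close to a subspace of $\ell_p^N$ with $N$ polynomial in $n$ [BLM]. The logarithmic factors in the embedding theorem have recently been removed [DK], [PT].

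For operators of *rank* $n$ they found, using a multiplier theorem of Bourgain [B], that no polynomial number of vectors suffices when $p\neq2$. They left open how many are needed. In this paper we identify the embedding problem to which that question belongs, and we show that this embedding problem has no polynomial solution.

The problem concerns the class $SQ_p$ of subspaces of quotients of $L_p$, which is also the class of quotients of subspaces of $L_p$. By Kwapień's theorem [K], these are the spaces $X$ for which $\|T\otimes I_X\|\le\|T\|$ for every operator $T$ on $\ell_p$. For $1<p<\infty$ and $K\ge 2$ define the following four quantities. Distances are Banach–Mazur distances.

- $N_p(n,K)$ is the least $N$ such that every $SQ_p$ space of dimension at most $n$ is within distance $K$ of a subspace of a quotient of $\ell_p^N$.
- $H_p(n,K)$ is the logarithm of the least number of normed spaces such that every $SQ_p$ space of dimension at most $n$ is within distance $K$ of one of them.
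- $v_p(n,K)$ is the least $v$ such that $\pi_p(u)\le K\pi_p^{(v)}(u)$ for all operators $u$ of rank at most $n$.
- $k_p(n,K)$ is the least $k$ such that, for every $M$ and every subspace $E\subset\ell_p^M$ of dimension at most $n$, some operator on $\ell_p^M$ of rank at most $k$ and norm at most $K$ is the identity on $E$.

The last quantity is the uniformity function for the uniform approximation property of $L_p$ [PR], [JP]. Bourgain [B] showed that for $p\ne2$ it is superpolynomial and at most exponential. We know of no earlier nontrivial estimate of $N_p$ or $H_p$ for $1<p\ne2<\infty$. Every finite-dimensional space is an $SQ_1$ space, and the entropy of that class was studied by Pisier [P].

In Section III we prove two theorems. Theorem 3.3 says that the four quantities, for $p$ and for the conjugate exponent $p'$, all bound one another polynomially. Theorem 3.4 says that, for $p\ne 2$,
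$$N_p(n,K),\ H_p(n,K)\ \ge\ 2^{n^c}\qquad\text{for all } K\le 2^{(\log n)^{1/14}},$$
where $c>0$ depends only on $p$. The same bound follows for $v_p$ and $k_p$. In contrast, the subspaces of $L_p$ and the quotients of $L_p$ have polynomial entropy. We do not determine the best $c$.

The lower bound rests on a matrix constructed in Section II. It has order $2^m$ and rank polynomial in $m$, and its off-diagonal part factors through $L_p$ with small norm. As in [B], we work on the Cantor group. We measure errors by square functions, which lets us multiply them by arbitrary characters. This is the mechanism of Meyer's lemma in Fefferman's work on the disc multiplier [F]. It allows one random choice to be used many times, an idea familiar from pseudorandom generators (see, e.g., [INW]).

Scalars are real and logarithms are to base 2. The letters $C$ and $c$ denote positive constants depending only on $p$. The notation for summing norms is that of [T-J].

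## II. Preparations for the main result

In this section $2<p<\infty$ and $\theta=\frac12-\frac1p$. All probability spaces are finite.

Let $e$ be a random real kernel on $\Gamma\times\Gamma$, where $\Gamma$ is a finite set. A *representation* of $e$ consists of a finite set $\Omega$ and random vectors $a(x,\omega)$, $b(y,\omega)$ in a Euclidean space $\mathcal H$ such that, at every sample point,
$$e(x,y)=\sum_{\omega\in\Omega}\langle a(x,\omega),b(y,\omega)\rangle .$$
Its *cost* is
$$\max_x\Big(\sum_\omega\big(\mathbb E|a(x,\omega)|^2\big)^{p/2}\Big)^{1/p}\cdot\max_y\Big(\sum_\omega\big(\mathbb E|b(y,\omega)|^2\big)^{p'/2}\Big)^{1/p'}.$$
Let $[e]$ be the infimum of the costs.

The vectors may always be taken to be functions of $e$. Indeed, replace $a$ by $(\mathbb P(s\mid e)^{1/2}a_s)_s$, where $s$ runs over the sample points, and do the same for $b$. The cost does not change. Thus $[e]$ depends only on the law of $e$.

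**Lemma 2.1.**

(i) *$[\,\cdot\,]$ is a seminorm. If the probability space is partitioned into events of probabilities $w_s$, and $e_s$ is $e$ conditioned on the $s$-th event, then $[e]\le\sum_s w_s[e_s]$.*

(ii) *For a fixed map $f:\Gamma'\to\Gamma$, the pullback $e(f(x),f(y))$ has seminorm at most $[e]$.*

(iii) *If $\kappa(x,y)=\langle h(x),h(y)\rangle$, where the $h(x)$ are random unit vectors, then the entrywise product satisfies $[\kappa e]\le[e]$. No independence is assumed.*

(iv) *If $e$ and $e'$ are independent, then $[ee']\le[e][e']$.*

(v) *If $\Gamma$ is an abelian group and $e(x,y)=e(x-y)$, then $[e]\le\big(\sum_z(\mathbb E\,e(z)^2)^{p/2}\big)^{1/p}$.*

**Proof.** A representation can be rescaled so that the $p$-th power of the first factor in its cost and the $p'$-th power of the second both equal the cost. Taking disjoint unions of the sets $\Omega$ then gives the triangle inequality. Extending a representation of $e_s$ by zero off the $s$-th event multiplies its cost by $w_s$. This proves (i), and (ii) is clear.

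For (iii) use $a(x,\omega)\otimes h(x)$ and $b(y,\omega)\otimes h(y)$. For (iv) use $a\otimes a'$ and $b\otimes b'$ on $\Omega\times\Omega'$, noting that $\mathbb E|a\otimes a'|^2=\mathbb E|a|^2\,\mathbb E|a'|^2$. For (v) take $\Omega=\Gamma$, $a(x,\omega)=e(x-\omega)$ and $b(y,\omega)=1_{\{y=\omega\}}$. ∎

In the rest of this section $U,V,W$ are finite-dimensional vector spaces over $\mathbb F_2$. For $U\subset V$ define a kernel on $V^*$ by
$$\kappa_U(x,y)=1_{U^\perp}(x-y)=\frac1{|U|}\sum_{\gamma\in U}(-1)^{x(\gamma)}(-1)^{y(\gamma)}.$$
It has the form required in Lemma 2.1 (iii). Also $\kappa_{U+U'}=\kappa_U\kappa_{U'}$, and $\kappa_V$ is the identity matrix. The *error* of a random subspace $U$ of a fixed space $V$ is
$$\operatorname{err}(U)=\sup_W\,[\kappa_{U\otimes W}-\kappa_{V\otimes W}].$$

We record three consequences of the definition.

(a) For a fixed $W$, the subspace $U\otimes W$ of $V\otimes W$ has error at most $\operatorname{err}(U)$.

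(b) If $\pi:V\to V'$ is a fixed linear map, then $[\kappa_{\pi U\otimes W}-\kappa_{\pi V\otimes W}]\le\operatorname{err}(U)$, because this kernel is a pullback under $(\pi\otimes I)^*$. In particular, surjections do not increase the error.

(c) Suppose $U'\subset U\subset V$ and that, conditionally on $U$, the subspace $U'$ has error at most $\epsilon'$ in $U$. Then $\operatorname{err}(U')\le\operatorname{err}(U)+\epsilon'$, by (b) and Lemma 2.1 (i).

The next proposition is the only place where $p\ne2$ is used.

**Proposition 2.2.** *A uniformly distributed $d$-dimensional subspace of $\mathbb F_2^m$ has error at most $C2^{-\theta d}$.*

**Proof.** First let $U$ be a uniformly distributed hyperplane in $V=\mathbb F_2^j$, and write $U^\perp=\{0,x_0\}$. As a function of $x-y$, the kernel $e=\kappa_U-\kappa_V$ is the indicator of $\{x_0\}$. Lemma 2.1 (v) gives $[e]\le(2^j-1)^{-\theta}$.

Identify $(V\otimes W)^*$ with the space of linear maps $z:W\to V^*$. Then $\kappa_{U\otimes W}-\kappa_{V\otimes W}$ is the indicator of the set of $z$ whose range is exactly $\{0,x_0\}$. Such a map takes the value $x_0$ on half of $W$. Hence
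$$(\kappa_{U\otimes W}-\kappa_{V\otimes W})(z)=\frac2{|W|}\sum_{w\in W}\kappa_{U\otimes W}(z)\,e(z(w)).$$
By Lemma 2.1 (i)–(iii), $\operatorname{err}(U)\le2(2^j-1)^{-\theta}$.

To obtain the general case, pass successively to random hyperplanes and use (c). The error is at most $\sum_{j>d}2(2^j-1)^{-\theta}$. ∎

An *$(m,d,L,\epsilon)$-system* is a list of at most $L$ subspaces of $\mathbb F_2^m$, each of dimension at most $d$, such that a uniformly chosen member of the list has error at most $\epsilon$. Repetitions are allowed. By (b), $m$ can always be decreased.

Systems can be *composed*. Given an $(m,d,L,\epsilon)$-system and a $(d,d',L',\epsilon')$-system, map $\mathbb F_2^d$ onto each member of the first and take the images of the members of the second. By (b) and (c), the result is an $(m,d',LL',\epsilon+\epsilon')$-system.

Errors add under composition, so they must be made small. Summing $D$ independent members of a system raises the error to the power $D$, but does the same to $L$. The following proposition shares that expense among many tensor factors. The point is that the exponent of $L$ is $g+D$ rather than $gD$.

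**Proposition 2.3.** *If there is an $(m,d,L,\epsilon)$-system, then for all positive integers $g$ and $D$ there is an*
$$\big(m^g,\ (Dd)^g,\ L^{g+D},\ gD^g\epsilon^D\big)\text{-system}.$$

**Proof.** Put $V=\mathbb F_2^m$. We may assume that the list has exactly $L$ members, and we write it as $(U_s)_{s\in\mathbb Z_L}$. Let $s_1,\dots,s_g,t_1,\dots,t_D$ be independent and uniform in $\mathbb Z_L$, and set
$$U^i=\sum_{j=1}^D U_{s_i+t_j},\qquad U=U^1\otimes\cdots\otimes U^g\subset V^{\otimes g}.$$
Only the error of $U$ needs to be estimated.

For fixed $i$ the labels $s_i+t_j$, $1\le j\le D$, are independent and uniform. Moreover
$$\kappa_{U^i\otimes W}-\kappa_{V\otimes W}=\prod_{j=1}^D\big(\kappa_{U_{s_i+t_j}\otimes W}-\kappa_{V\otimes W}\big).$$
So $\operatorname{err}(U^i)\le\epsilon^D$ by Lemma 2.1 (iv).

Fix $W$, and for $0\le i\le g$ put
$$F_i=V^{\otimes i}\otimes U^{i+1}\otimes\cdots\otimes U^g\otimes W.$$
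We must estimate $[\kappa_{F_0}-\kappa_{F_g}]$. Fix $1\le i\le g$. For $J=(j_{i+1},\dots,j_g)\in\{1,\dots,D\}^{g-i}$ define
$$P_J=\Big(\bigotimes_{l>i}U_{s_l+t_{j_l}}\Big)\otimes W,\qquad A_J=V^{\otimes(i-1)}\otimes U^i\otimes P_J,\qquad B_J=V^{\otimes i}\otimes P_J .$$
Then $F_{i-1}=\sum_JA_J$ and $F_i=\sum_JB_J$. Order the indices $J$ and replace the spaces $A_J$ by $B_J$ one at a time. This gives
$$\kappa_{F_{i-1}}-\kappa_{F_i}=\sum_J\kappa_{G_J}\,(\kappa_{A_J}-\kappa_{B_J}),\qquad G_J=\sum_{J'<J}B_{J'}+\sum_{J'>J}A_{J'}.$$
The space $G_J$ depends on $U^i$ in a complicated way, but by Lemma 2.1 (iii) the factor $\kappa_{G_J}$ may be discarded.

Now fix $J$ and condition on the labels $s_l+t_{j_l}$, $l>i$. Each of them contains its own independent uniform summand $s_l$, so together they are independent of $(s_i,t_1,\dots,t_D)$. The conditioning therefore fixes $P_J$ and leaves the law of $U^i$ unchanged. Conditionally, $\kappa_{A_J}-\kappa_{B_J}$ is a pullback of $\kappa_{U^i\otimes W'}-\kappa_{V\otimes W'}$ for the fixed space $W'=V^{\otimes(i-1)}\otimes P_J$. By Lemma 2.1 (i) and (ii), $[\kappa_{A_J}-\kappa_{B_J}]\le\epsilon^D$. There are at most $gD^g$ pairs $(i,J)$. ∎

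**Proposition 2.4.** *There is $\beta=\beta(p)$ such that for all large $M$ there is an $\big(M,\lfloor\sqrt M\rfloor,M^\beta,2^{-(\log M)^{1/5}}\big)$-system.*

**Proof.** Let $r_0$ be an integer and put $r_{i+1}=\lceil r_i^{3/2}\rceil$. If $r_0$ is large enough, then
$$r_{i+1}\,r_i^{\,r_{i+1}}\,2^{-r_i^2}\le2^{-r_{i+1}}\qquad\text{for all } i.$$
Proposition 2.2 gives an $(m_0,d_0,L_0,2^{-r_0})$-system in which $d_0$ depends only on $r_0$ and $p$, while $m_0$ is as large as we please. Apply Proposition 2.3 repeatedly, with $g=r_{i+1}$ and $D=r_i$. We get $(m_i,d_i,L_i,2^{-r_i})$-systems with $\log m_i=r_1\cdots r_i\log m_0$ and
$$\frac{\log L_{i+1}}{\log m_{i+1}}=\Big(1+\frac{r_i}{r_{i+1}}\Big)\frac{\log L_i}{\log m_i},\qquad \frac{\log d_{i+1}}{\log m_{i+1}}=\frac{\log d_i}{\log m_i}+\frac{\log r_i}{\log m_i}.$$
The series $\sum_i(\log r_i)/(r_1\cdots r_i)$ converges, so we can fix $m_0$ large enough that $d_i\le m_i^{1/3}$ for all $i$. The product $\prod_i(1+r_i/r_{i+1})$ also converges, so $L_i\le m_i^\alpha$ for some $\alpha=\alpha(p)$.

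Given a large $M$, let $i$ be the largest index with $m_i\le\sqrt M$, and put $g=\lceil\log M/\log m_i\rceil$. Then $M\le m_i^g\le M^{3/2}$. Proposition 2.3 with $D=1$ gives an $(M,\lfloor\sqrt M\rfloor,M^{2\alpha},g2^{-r_i})$-system. Since $r_j\le r_{j+1}^{2/3}$, we have $r_1\cdots r_{i+1}\le r_{i+1}^3$. Therefore
$$\log M<2\log m_{i+1}\le Cr_i^{9/2}.$$
Thus $r_i\ge c(\log M)^{2/9}$. Since $g\le\log M$, the result follows. ∎

**Corollary 2.5.** *There is $a=a(p)$ such that for all large $m$ the following holds, with $\epsilon=2^{-(\log m)^{1/12}}$. There are a set $\Gamma$ of cardinality $2^m$, a matrix $R$ on $\Gamma\times\Gamma$ of rank at most $m^a$ with ones on the diagonal, and vectors $a_x\in L_p$, $b_y\in L_{p'}$ such that*
$$R(x,y)-1_{\{x=y\}}=\langle a_x,b_y\rangle,\qquad\|a_x\|_p\le1,\qquad\|b_y\|_{p'}\le\epsilon .$$

**Proof.** Put $\lambda=\log m$. Compose the systems of Proposition 2.4 for $M=m,\lfloor\sqrt m\rfloor,\dots$, stopping as soon as the dimension is at most $2^{\sqrt\lambda}$. There are at most $\log\lambda$ steps, each with error at most $2^{-\lambda^{1/10}}$. The resulting list has length at most $m^{2\beta}$.

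Put $r=\lfloor\lambda^{1/4}\rfloor$ and $h=\lceil\sqrt\lambda\,\rceil$. Tensor a uniformly distributed $r$-dimensional subspace of $\mathbb F_2^{2r}$ with $\mathbb F_2^{2^{j-1}}$. By Proposition 2.2 and (a), this gives an $(r2^j,r2^{j-1},2^{2r^2},C2^{-\theta r})$-system. Continue the composition with these systems, for $j=h,h-1,\dots,1$. Since $2^{2r^2h}\le m^3$, we obtain for large $m$ an
$$\big(m,\ r,\ m^{2\beta+3},\ 2^{-\lambda^{1/11}}\big)\text{-system}.$$

Let $U$ be a random member of this system. Put $\Gamma=(\mathbb F_2^m)^*$ and $R=\mathbb E\,\kappa_U$. The rank of $R$ is at most the cardinality of the union of the subspaces in the list, hence at most $2^rm^{2\beta+3}\le m^{2\beta+4}$.

Take a representation of $\kappa_U-\kappa_{\mathbb F_2^m}$ of cost less than $\epsilon$, and take expectations. This writes $R-I$ in the required form, with $a_x\in\ell_p(\Omega;L_2(\mathcal H))$ and $b_y$ in the dual space. Finally, $\ell_p(\Omega;L_2(\mathcal H))$ embeds isometrically into $L_p$ by means of Gaussian variables, and the functionals $b_y$ extend to $L_p$ with the same norms. ∎

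## III. Discretizing subspaces of quotients of $L_p$

Now let $1<p<\infty$. The dual of a finite-dimensional $SQ_p$ space is an $SQ_{p'}$ space, and the same holds for subspaces of quotients of $\ell_p^N$ and $\ell_{p'}^N$. Hence
$$N_p=N_{p'},\qquad H_p=H_{p'}.$$

We use two published theorems, in a weak form.

**(A)** [BLM] Every $d$-dimensional subspace of $L_p$ is within distance 2 of a subspace of $\ell_p^N$, with $N\le Cd^{p+1}$.

**(B)** [JS, Theorem 3.2] If the domain of $u$ has dimension $d$, then $\pi_p(u)\le2\pi_p^{(v)}(u)$ with $v\le Cd^{p+1}$.

An *$SQ_p$ seminorm* on $\mathbb R^d$ is a seminorm of the form $\rho(w)=\|Jw\|$, where $J$ is a linear map into an $SQ_p$ space. The basic example is the following. If finitely many vectors $x_i$ span $\mathbb R^d$ and $a_i\in L_p$, put
$$\rho(w)=\inf\Big\{\Big\|\sum t_ia_i\Big\|_p:\ \sum t_ix_i=w\Big\}.\tag{$*$}$$
This seminorm comes from a quotient of the span of the $a_i$, and $\rho(x_i)\le\|a_i\|_p$. If $\xi\in\mathbb R^d$ and $b\in L_{p'}$ satisfy $\langle x_i,\xi\rangle=\langle a_i,b\rangle$ for all $i$, then $|\langle w,\xi\rangle|\le\|b\|_{p'}\rho(w)$ for all $w$.

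The first lemma is a standard Hahn–Banach argument of the kind used in [K].

**Lemma 3.1.** *Let $x_1,\dots,x_M$ span $\mathbb R^d$, and let $z_1,\dots,z_k\in\mathbb R^d$. Suppose that $\sum_j\rho(z_j)^p\le K^p\sum_i\rho(x_i)^p$ for every $SQ_p$ seminorm $\rho$. Then there is $A:\ell_p^M\to\ell_p^k$ with $\|A\|\le K$ and $z_j=\sum_iA_{ji}x_i$ for all $j$.*

**Proof.** Fix $\xi_1,\dots,\xi_k\in\mathbb R^d$, and let $\nu$ be the projective norm of the matrix $(\langle x_i,\xi_j\rangle)$ in $\ell_p^M\otimes\ell_{p'}^k$. The supremum of $\sum_{i,j}A_{ji}\langle x_i,\xi_j\rangle$ over $\|A\|\le K$ is $K\nu$. By separation, it is enough to prove that $\sum_j\langle z_j,\xi_j\rangle\le K\nu$.

After rescaling the terms of an optimal projective representation, we can write $\langle x_i,\xi_j\rangle=\langle a_i,b_j\rangle$ with $a_i\in\ell_p$, $b_j\in\ell_{p'}$ and $\sum\|a_i\|_p^p=\sum\|b_j\|_{p'}^{p'}=\nu$. With $\rho$ as in $(*)$, Hölder's inequality gives
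$$\sum_j\langle z_j,\xi_j\rangle\le\sum_j\rho(z_j)\|b_j\|_{p'}\le K\nu^{1/p}\nu^{1/p'}=K\nu.\qquad ∎$$

**Lemma 3.2.** *Let $d\le n$ and $0<\delta\le1$. There is a family of at most $2^{H_p(n,K)}(3K/\delta)^{n^2}$ seminorms $\rho'$ on $\mathbb R^d$, all satisfying $\rho'(e_i)\le K$, with the following property. For every $SQ_p$ seminorm $\rho$ with $\max_i\rho(e_i)\le1$, some $\rho'$ in the family satisfies*
$$\rho(w)-\delta\|w\|_1\le\rho'(w)\le K\rho(w)+\delta\|w\|_1\qquad(w\in\mathbb R^d).$$

**Proof.** There is a linear map $J$ into one of the spaces $X'$ in the definition of $H_p(n,K)$ such that $\rho(w)\le\|Jw\|\le K\rho(w)$. Replace each $Je_i$ by a nearest point in a fixed $\delta$-net of $KB_{X'}$. The net can be chosen with at most $(3K/\delta)^n$ points. ∎

**Theorem 3.3.** *For $1<p<\infty$ there is $C$ such that, for all $n\ge2$ and $K\ge2$,*

(i) $N_p(n,K^C)\le\big(nK\,v_{p'}(n,K)\big)^C$,

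(ii) $H_p(n,K^C)\le\big(nK\,N_p(n,K)\big)^C$,

(iii) $k_p(n,K^C)\le\big(nK\,H_p(n,K)\big)^C$,

(iv) $v_p(n,K^C)\le\big(nK\,k_p(n,K)\big)^C$.

*Consequently each of $N_p,H_p,k_p,v_p,k_{p'},v_{p'}$ bounds each of the others in this sense.*

**Proof.** *(i)* Let $Q:Y\to X$ be a quotient map, with $Y\subset L_p$ and $\dim X\le n$. Put $v=v_{p'}(n,K)$. Let $S$ be a nonempty finite subset of $B_X$, with uniform probability measure $\mu$. We claim that there is a subspace $Y_S\subset Y$ of dimension at most $K^Cv$ such that, for at least half of the points $x\in S$,
$$\text{some } a\in Y_S \text{ satisfies } \|a\|_p\le4K \text{ and } \|Qa-x\|\le\tfrac14.\tag{3.1}$$

We begin with the duality used in [JS, Section IV]. Let $\mathcal C\subset L_p(\mu)\otimes X$ be the convex hull of the tensors $\sum_{i=1}^vh_i\otimes x_i$ for which
$$\sum\|x_i\|^p\le1,\qquad\Big\|\sum t_ih_i\Big\|_p\le\|t\|_p\quad\text{for all } t.$$
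A linear functional on $L_p(\mu)\otimes X$ is an operator $u:L_p(\mu)\to X^*$, and its supremum on $\mathcal C$ is $\pi_{p'}^{(v)}(u)$. The function $\iota(x)=x$ on $S$ is a tensor of the same form with $|S|$ terms. Its value under $u$ is therefore at most $\pi_{p'}(u)\le K\pi_{p'}^{(v)}(u)$. Since $\mathcal C$ is compact, $\iota\in K\mathcal C$.

Write $\iota=K\,\mathbb E\sum_ih_i\otimes x_i$, with a random tensor as above. Lift each $x_i$ to a vector $a_i\in Y$ of the same norm, and put $F=K\sum_ih_i\otimes a_i$. By Fubini's theorem, $\|F\|_{L_p(\mu;L_p)}\le K$. Also $Q(\mathbb EF(x))=x$ for all $x\in S$.

We now use Maurey's empirical method. The space $L_p(\mu;L_p)$ has type $s=\min(p,2)$. Hence the average $\bar F$ of $r$ independent copies of $F$ satisfies
$$\mathbb E\|\bar F-\mathbb EF\|\le CKr^{1/s-1}.$$
For some $r\le K^C$ we can thus fix a realization with $\|\bar F-\mathbb EF\|\le1/16$. It has $\|\bar F\|\le K$, and its values lie in a subspace $Y_S\subset Y$ of dimension at most $rv$. By Chebyshev's inequality, each of the two conditions in (3.1) fails for $a=\bar F(x)$ on a set of measure at most $4^{-p}$. This proves the claim.

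Apply the claim to a $\frac14$-net of $B_X$ with at most $9^n$ points. Remove the points for which (3.1) holds and repeat. After at most $5n$ rounds no point is left. Let $Y_0$ be the sum of the subspaces obtained, so that $\dim Y_0\le5nK^Cv$.

Every point of $B_X$ is within $\frac12$ of $Q(4KB_{Y_0})$. By iteration, $B_X\subset Q(8KB_{Y_0})$. Thus $X$ is within distance $8K$ of a quotient of $Y_0$. Now apply (A) to $Y_0$.

*(ii)* Put $N=N_p(n,K)$. It is enough to divide the spaces $X=Y/Z$, with $Z\subset Y\subset\ell_p^N$ and $\dim X\le n$, into few classes of diameter at most 2.

Choose an Auerbach basis of $X$, with norm one lifts $f_i$, and an Auerbach basis $(z_j)$ of $Z$. In the resulting coordinates,
$$\|t\|_X=\min_s\Big\|\sum t_if_i+\sum s_jz_j\Big\|_p,\qquad\|t\|_1\le n\|t\|_X .$$
A minimizing $s$ satisfies $|s_j|\le2\|t\|_1$ for every $j$.

Divide $[-1,1]$ into intervals of length $\delta=1/(12nN^2)$. Put two spaces $X$ and $X'$ in the same class if the dimensions of their spaces $Y$ and $Z$ agree and corresponding coordinates of the vectors $f_i,z_j$ lie in the same intervals. In that case
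$$\|t\|_{X'}\le\|t\|_X+N\delta(1+2N)\|t\|_1\le\tfrac54\|t\|_X,$$
and the same holds with $X$ and $X'$ exchanged. There are at most $(N+1)^2(24nN^2)^{N^2}$ classes. Hence $H_p(n,2K)\le CN^2\log(nN)$.

*(iii)* Let $E\subset\ell_p^M$ have dimension $d\le n$ and Auerbach basis $f_1,\dots,f_d$. Put
$$x_i=(f_1(i),\dots,f_d(i))\in\mathbb R^d,\qquad w_i=\|x_i\|_p^p/d.$$
Then $\sum w_i=1$. Let $y$ be the random vector which equals $w_i^{-1/p}x_i$ with probability $w_i$. It satisfies $\|y\|_1\le d$. For a seminorm $\rho$ write
$$|\rho|=\Big(\sum_i\rho(x_i)^p\Big)^{1/p}=\big(\mathbb E\rho(y)^p\big)^{1/p}.$$
We have $\rho(e_l)\le|\rho|$ for each $l$. To see this, choose a functional $\xi$ dominated by $\rho$ with $\xi_l=\rho(e_l)$, and note that $|\xi_l|\le\|\sum_j\xi_jf_j\|_p\le|\rho|$.

Take the family of Lemma 3.2 with $\delta=1/(10n)$. Its members satisfy $\rho'(y)\le Kn$. By Hoeffding's inequality and a union bound there are $k\le(nKH_p(n,K))^C$ values $y_1,\dots,y_k$ of $y$ such that
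$$\Big|\frac1k\sum_j\rho'(y_j)^p-\mathbb E\rho'(y)^p\Big|\le10^{-p}$$
for every $\rho'$ in the family. Put $z_j=k^{-1/p}y_j$. Then $(\sum_j\rho'(z_j)^p)^{1/p}$ differs from $|\rho'|$ by at most $0.1$.

Let $\rho$ be an $SQ_p$ seminorm with $|\rho|=1$, and let $\rho'$ be given by Lemma 3.2. On all values of $y$ we have $\rho-0.1\le\rho'\le K\rho+0.1$. So $0.9\le|\rho'|\le K+0.1$, and
$$\frac{0.7}K\le\Big(\sum_j\rho(z_j)^p\Big)^{1/p}\le K+0.3 .$$
By homogeneity, the two quantities $\sum_j\rho(z_j)^p$ and $\sum_i\rho(x_i)^p$ are within a factor $(2K)^p$ of each other for every $SQ_p$ seminorm. In particular the $z_j$ span $\mathbb R^d$.

Apply Lemma 3.1 in both directions. We get $A:\ell_p^M\to\ell_p^k$ and $B:\ell_p^k\to\ell_p^M$, each of norm at most $2K$, which carry $(x_i)$ to $(z_j)$ and back. Then $BA$ is the identity on $E$, so $k_p(n,4K^2)\le k$.

*(iv)* Let $u:X\to Y$ have rank at most $n$, and let $x_1,\dots,x_M\in X$ have weak $\ell_p$ norm at most 1. The subspace
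$$E=\{(\langle ux_i,y^*\rangle)_i:\ y^*\in Y^*\}\subset\ell_p^M$$
has dimension at most $n$. Let $T$ be an operator on $\ell_p^M$ which is the identity on $E$, has norm at most $K$, and has rank at most $k=k_p(n,K)$.

Put $z_i=\sum_jT_{ij}x_j$. Then $uz_i=ux_i$, the family $(z_i)$ has weak $\ell_p$ norm at most $K$, and it spans a subspace $X_0$ of dimension at most $k$. By (B),
$$\Big(\sum\|ux_i\|^p\Big)^{1/p}\le K\pi_p(u|_{X_0})\le2K\pi_p^{(v)}(u),\qquad v\le Ck^{p+1}.$$

The last assertion of the theorem follows by applying (i)–(iv) to both $p$ and $p'$ and using $N_p=N_{p'}$. ∎

**Theorem 3.4.** *Let $1<p\ne2<\infty$. There is $c>0$ such that for all large $n$, with $K=2^{(\log n)^{1/14}}$, the following hold.*

(i) *Some $n$-dimensional $SQ_p$ space has distance greater than $K$ from every subspace of a quotient of $\ell_p^N$, for all $N\le2^{n^c}$.*

(ii) *There are at least $2^{2^{n^c}}$ $SQ_p$ spaces, of one and the same dimension at most $n$, whose mutual distances exceed $K$.*

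(iii) *$v_p(n,K)\ge2^{n^c}$ and $k_p(n,K)\ge2^{n^c}$.*

**Proof.** Put $K_0=2^{(\log n)^{1/13}}$. We first show that $H_p(n,K_0)\ge2^{n^c}$. By duality we may assume $p>2$.

Take $R$, $a_x$, $b_y$ and $\epsilon$ from Corollary 2.5, with $m=\lfloor n^{1/a}\rfloor$. For large $n$ we have $1/\epsilon>K_0+2$. Write
$$R(x,y)=\langle u_x,\xi_y\rangle,\qquad u_x,\xi_y\in\mathbb R^d,\qquad d=\operatorname{rank}R\le n.$$
Choose a set $S_0\subset\Gamma$ of cardinality $d$ which maximizes $|\det(u_x)_{x\in S_0}|$, and use these vectors as the unit vector basis. By Cramer's rule, $\|u_x\|_1\le n$ for all $x$.

For each set $S$ with $S_0\subset S\subset\Gamma$, let $\rho_S$ be the seminorm $(*)$ formed from the pairs $(u_x,a_x)$, $x\in S$. Then
$$\rho_S(u_x)\le1\qquad(x\in S).$$
If $y\notin S$, then $\langle u_x,\xi_y\rangle=\langle a_x,b_y\rangle$ for every $x\in S$. Hence $|\langle w,\xi_y\rangle|\le\epsilon\rho_S(w)$ for all $w$. Since $\langle u_y,\xi_y\rangle=1$,
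$$\rho_S(u_y)\ge1/\epsilon\qquad(y\notin S).$$

Apply Lemma 3.2 with the constant $K_0$ and $\delta=1/n$. The seminorm $\rho'$ associated with $\rho_S$ is at most $K_0+1$ at $u_x$ for $x\in S$, and is greater than $K_0+1$ at $u_y$ for $y\notin S$. Thus $\rho'$ determines $S$. Counting the sets $S$ gives
$$H_p(n,K_0)\ge2^m-n-n^2\log(3K_0n)\ge2^{n^c}.$$

For large $n$, every fixed power of $K$ is less than $K_0$. Theorem 3.3 therefore gives $N_p(n,K),\,v_p(n,K),\,k_p(n,K)>2^{n^c}$, with a smaller $c$. This proves (iii). It also proves (i), since a space of dimension less than $n$ can be enlarged by an $\ell_p$-summand.

Finally, a maximal family of $SQ_p$ spaces of dimension at most $n$ with mutual distances greater than $K$ has at least $2^{H_p(n,K)}$ members. Passing to the most frequent dimension and decreasing $c$ gives (ii). ∎

**Remark.** By (A) and the proof of Theorem 3.3 (ii), the $n$-dimensional subspaces of $L_p$ are covered by $2^{n^C}$ Banach–Mazur balls of radius 4. By duality the same is true of the quotients of $L_p$. Combining the two operations raises the count by a full exponential.

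## IV. Examples and concluding remarks

For $p>2$ the matrix of Corollary 2.5 is itself an operator whose $p$-summing norm requires many vectors. Regard $R$ as an operator from $\ell_{p'}(\Gamma)$ to $\ell_\infty(\Gamma)$. Testing on the unit vectors gives $\pi_p(R)\ge2^{m/p}$. The operator $R-I$ factors through the map $w\mapsto\sum w_xa_x$, whose $p$-summing norm is at most $(\sum\|a_x\|_p^p)^{1/p}$. Hence
$$\pi_p^{(v)}(R)\le v^{1/p}+\epsilon\,2^{m/p}.$$

An operator of rank $n$ which factors through $L_2$ factors equally well through $\ell_2^n$. Theorem 3.4 rules out any polynomial analogue of this for other $p$.

**Proposition 4.1.** *Let $1<p\ne2<\infty$, and let $c$ and $K$ be as in Theorem 3.4. For large $n$ there is an operator $u:\ell_1^M\to\ell_\infty^{M'}$ of rank $n$ which factors through $L_p$ with constant 1, but every factorization $u=BA$ through $\ell_p^N$ with $N\le2^{n^c}$ has $\|A\|\|B\|>K/4$.*

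**Proof.** Let $X$ be the space of Theorem 3.4 (i), and let $Q:Y\to X$ be a quotient map with $Y\subset L_p$. Let $u$ have the matrix $(\langle x,\xi\rangle)$, where $x$ and $\xi$ run through $\frac12$-nets of $B_X$ and $B_{X^*}$. Lifting the vectors $x$ to $Y$ and extending the functionals $\xi\circ Q$ to $L_p$ gives a factorization with constant 1.

Let $j:X\to\ell_\infty^{M'}$ be the evaluation map, so that $\|j^{-1}\|\le2$ on $jX$. If $u=BA$, then $j^{-1}B$ maps the range of $A$ onto $X$ with norm at most $2\|B\|$. Every point of $B_X$ has a preimage of norm at most $2\|A\|$. So $X$ is within distance $4\|A\|\|B\|$ of a quotient of a subspace of $\ell_p^N$. ∎

Theorem 3.3 shows that, for operators of rank $n$, the numbers of vectors needed for $\pi_p$ and for $\pi_{p'}$ are polynomially related, provided the accuracy $K$ may be raised to a fixed power. The theorem also gives upper estimates. Lifting a $\frac12$-net of $B_X$ and applying (A) shows that $N_p(n,4)\le2^{Cn}$. Hence, for a sufficiently large fixed $K$, all four quantities lie between $2^{n^c}$ and $2^{Cn}$ when $p\ne2$.

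We have not closed this gap. In particular, we do not know whether the growth is exactly exponential, as Figiel and Pełczyński showed it to be for $\pi_1$ [T-J, p. 184]. By Theorem 3.3, this is the case for sufficiently large accuracy constants if and only if, for every fixed $K$, the $SQ_p$ spaces of dimension at most $n$ have entropy exponential in $n$.

## References

[B] J. Bourgain, *A remark on the behaviour of $L^p$-multipliers and the range of operators acting on $L^p$-spaces*, Israel J. Math. **79** (1992), 193–206.

[BLM] J. Bourgain, J. Lindenstrauss and V. D. Milman, *Approximation of zonoids by zonotopes*, Acta Math. **162** (1989), 73–141.

[DK] F. Dai and E. Kosov, *Weighted empirical approximation of $L_p$ norms for $p\in(1,2)$*, arXiv:2612.02223.

[F] C. Fefferman, *The multiplier problem for the ball*, Ann. of Math. **94** (1971), 330–336.

[INW] R. Impagliazzo, N. Nisan and A. Wigderson, *Pseudorandomness for network algorithms*, Proc. 26th ACM Symposium on Theory of Computing (1994), 356–364.

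[JP] W. B. Johnson and G. Pisier, *The proportional UAP characterizes weak Hilbert spaces*, J. London Math. Soc. **44** (1991), 525–536.

[JS] W. B. Johnson and G. Schechtman, *Computing $p$-summing norms with few vectors*, Israel J. Math. **87** (1994), 19–31.

[K] S. Kwapień, *On operators factorizable through $L_p$ space*, Bull. Soc. Math. France, Mémoire **31–32** (1972), 215–225.

[P] G. Pisier, *On the metric entropy of the Banach–Mazur compactum*, Mathematika **61** (2015), 179–198.

[PR] A. Pełczyński and H. P. Rosenthal, *Localization techniques in $L^p$ spaces*, Studia Math. **52** (1975), 263–289.

[PT] D. M. Pellegrino and E. V. Teixeira, *Sharp discretization of $L_p$ norms*, arXiv:2611.40087.

[T-J] N. Tomczak-Jaegermann, *Banach–Mazur distances and finite-dimensional operator ideals*, Pitman Monographs and Surveys in Pure and Applied Mathematics **38**, Longman, 1989.
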